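\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cl}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\scal}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Steady solitons with unbounded curvature]{Steady solitons with quadratic scalar curvature decay and unbounded curvature in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge5$ we construct a complete gradient steady Ricci soliton with proper potential and linear volume growth on which the scalar curvature is comparable to $r^{-2}$, the Ricci curvature decays like $r^{-1}$, and the curvature tensor grows like $r^{1/2}$. It follows that the polynomial curvature estimate of Chan--Hsiao cannot be improved to a uniform bound in any dimension in which it is stated, and that the four-dimensional curvature estimates and decay dichotomy for steady solitons fail already in dimension five. The five-dimensional example is a resolution of a quotient of the cigar times $T^3$. It converges at infinity to a flat orbifold cylinder, along which sixteen Eguchi--Hanson bubbles shrink.
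\end{abstract}

\maketitle

\section{Introduction}
Ricci solitons generate self-similar Ricci flows and serve as models for singularities. A basic problem is to decide to what extent their curvature tensor is controlled by its traces.

A \textit{gradient steady Ricci soliton} is a triple $(\M^n,g,f)$ with
\begin{equation}
\Ric+\Hess f=0 .
\end{equation}
We write $F:=-f$, $\scal$ for the scalar curvature, and $r$ for the distance to a fixed point $q_0$.
\vskip0.2cm

In dimension at most three, $\Ric$ determines $\Rm$. In dimension four, Munteanu--Wang \cite{MW15} found that the soliton equation still allows one to bound $\Rm$ by $\scal$ on shrinkers. For steady solitons this was developed by Cao--Cui \cite{CC20} and Chan \cite{C19}: a complete non-Ricci flat four-dimensional steady soliton with $\scal\to0$ at infinity satisfies $|{\Rm}|\le C\scal$. If moreover $f$ is proper and $\scal=O(r^{-1})$, then Chan--Zhu \cite{CZ22} proved that the curvature is comparable to $r^{-1}$ or to $e^{-r}$, as predicted by Munteanu--Sung--Wang \cite{MSW19}.

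In higher dimensions the known estimates allow growth. Wu \cite{Wu25} obtained an exponential bound when $\Ric>0$ and $\scal$ attains its maximum. Chan--Hsiao \cite{CH25} showed that $|{\Rm}|$ grows at most polynomially if $f$ is proper and $|{\Ric}|=O(r^{-1})$. If instead $|{\Ric}|=O(r^{-1-\epsilon})$, they showed that $\Rm$ is bounded and the soliton is asymptotic to a smooth cylinder, and Hsiao \cite{H26} extended this to every integrable monotone decay rate. The optimal bound for $\Rm$ is asked for in \cite{CH25}, and \cite{H26} records the folklore conjecture that $\Rm$ is always bounded. Products with Ricci flat manifolds of unbounded curvature violate that conjecture in a trivial way, but their potential is not proper and their Ricci curvature does not decay unless it vanishes.
\vskip0.2cm

Our main result shows that polynomial growth does occur, starting from the lowest possible dimension.

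\begin{thm}\label{main}
For every $n\ge5$ there are a complete gradient steady Ricci soliton $(\M^n,g,f)$ and a constant $C$ such that, for $r\gg1$,
\begin{gather}
C^{-1}r\le -f\le Cr,\qquad C^{-1}r\le\vol B(q_0,r)\le Cr,\label{m1}\\
C^{-1}r^{-2}\le\scal\le Cr^{-2},\label{m2}
\end{gather}
and
\begin{equation}\label{m3}
0<\limsup_{r\to\infty}r|{\Ric}|<\infty,\qquad 0<\limsup_{r\to\infty}r^{-1/2}|{\Rm}|<\infty .
\end{equation}
\end{thm}

Together with \cite{C19}, this determines the dimensions in which linear Ricci decay bounds the curvature.

\begin{cl}\label{cor1}
The statement ``every complete non-Ricci flat $n$-dimensional gradient steady Ricci soliton with proper potential and $|{\Ric}|=O(r^{-1})$ has bounded curvature'' holds if and only if $n\le4$.
\end{cl}

The examples also have a different structure at infinity from those covered by \cite{CH25,H26}.

\begin{cl}\label{cor2}
For $n=5$, every pointed Gromov--Hausdorff limit at infinity of the soliton constructed for Theorem \ref{main} is a flat orbifold $\R\times(T^4/\pm1)$. Along suitable divergent sequences, rescalings of it converge to the product of $\R$ with the Eguchi--Hanson space. In particular, a steady soliton with proper potential, linear volume growth, integrable scalar curvature and $\Ric\to0$ need not be asymptotic to a smooth cylinder.
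\end{cl}

\begin{rmk}
By \eqref{m2}, the linear-or-exponential dichotomy for $\scal$, valid in dimension four when $f$ is proper and $\scal=O(r^{-1})$, fails for all $n\ge5$. The conjecture in \cite{MSW19} assumes $|{\Rm}|\to0$ and is not contradicted.
\end{rmk}

\begin{rmk}
We do not decide whether growth of arbitrarily high degree occurs in dimension five, nor whether $|{\Ric}|=o(r^{-1})$ forces bounded curvature. Our examples are not $\kappa$-noncollapsed at large scales.
\end{rmk}

The mechanism behind Theorem \ref{main} is due to Brendle--Kapouleas \cite{BK17}. Answering a question of Page, they showed that oppositely oriented Eguchi--Hanson bubbles in $T^4/\pm1$ interact, and used this to construct a compact ancient Ricci flow with curvature of size $|t|^{1/2}$. Lemma \ref{interaction} is their flux computation for a different configuration, and it relies on the analysis of Biquard \cite{B13}; see also \cite{DO24}. Families of Eguchi--Hanson spaces were glued along a submanifold by Joyce--Karigiannis \cite{JK21} in $G_2$ geometry. K\"ahler steady solitons on resolutions were constructed by Biquard--Macbeth \cite{BM17} and Sch\"afer \cite{S21}.

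Our starting point is that a quotient of the cigar times $T^3$ is singular along eight lines, each of which meets a far level set twice, with opposite orientations. Resolving the lines therefore produces interacting bubbles on the level sets. Their area parameter $\zeta$ is almost constant across the tip of the cigar and satisfies $\zeta'\approx-c\zeta^3$ along the end, with $c>0$. Thus $|{\Rm}|\approx\zeta^{-1}\approx r^{1/2}$, while $|{\Ric}|\approx|\zeta'|/\zeta\approx r^{-1}$.
\vskip0.2cm

Section \ref{s2} describes the model spaces. Section \ref{s3} constructs approximate solitons, and Section \ref{s4} proves the linear estimate. The soliton is obtained in Section \ref{s5}, and its curvature is estimated in Section \ref{s6}.

\section{Preliminaries}\label{s2}
\subsection{Steady solitons}
For a metric $g$ and a vector field $X$ put
\[
E(g,X)=-2\Ric+\mathcal L_Xg,\qquad \Delta_X=\Delta+\nabla_X,\qquad Lh=\Delta_Xh+2\Rm(h),
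\]
where $\Rm(h)_{ij}=R_{ikjl}h_{kl}$ and $\Rm(g)=\Ric$. The following identities are standard \cite{H95}.

\begin{lm}\label{identities}
If $E(g,X)=0$, then $\Delta X+\Ric(X)=0$. If also $X=\nabla F$, then
\[
\scal=\Delta F,\quad\nabla\scal=-2\Ric(X),\quad\Delta_X\scal=-2|{\Ric}|^2,\quad L\Ric=0 .
\]
\end{lm}

Let $W(h)^k=(g+h)^{ij}(\Gamma(g+h)-\Gamma(g))^k_{ij}$ be the DeTurck field. If $X^\flat$ is closed, then
\begin{equation}\label{deturck}
E(g+h,X+W(h))=E+Lh+Q(h),
\end{equation}
where $E=E(g,X)$ and
\[
Q(h)=E*h+h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\]
with coefficients depending smoothly on $h$. For $g=N^2dx^2+\gamma_x$, with $\nu=N^{-1}\partial_x$ and $K=\partial_x\gamma/2N$, we have
\begin{equation}\label{block}
\begin{aligned}
\Ric^{\tan}&=\Ric(\gamma)-N^{-1}\Hess_\gamma N-N^{-1}\partial_xK+2K^2-(\tr K)K,\\
\Ric(\nu,\cdot)^{\tan}&=\dv K-d\tr K,\\
\Ric(\nu,\nu)&=-N^{-1}\Delta_\gamma N-\nu(\tr K)-|K|^2 .
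\end{aligned}
\end{equation}

\subsection{The Eguchi--Hanson space}
Let $e_0$ be the Euclidean metric on $\R^4$, and let $J$ be the complex structure with coordinates $\xi_0+i\xi_1$, $\xi_2+i\xi_3$. Let $P$ be the restriction of $e_0$ to the span of $\xi$ and $J\xi$. For $\zeta>0$,
\[
e_\zeta=\frac{|\xi|^2}{\sqrt{|\xi|^4+\zeta^2}}P+\frac{\sqrt{|\xi|^4+\zeta^2}}{|\xi|^2}(e_0-P)
\]
extends to a complete hyperk\"ahler metric on the minimal resolution $Z$ of $\mathbb C^2/\pm1$. Put $D\psi=\Hess\psi+\Hess\psi(J\cdot,J\cdot)$, $H=-\frac18D|\xi|^{-2}$, and $o=\zeta\partial_\zeta e_\zeta$. Then
\[
e_\zeta=e_0+\zeta^2H+O(\zeta^4|\xi|^{-8}),\qquad o=2\zeta^2H+O(\zeta^4|\xi|^{-8}).
\]

\begin{lm}\label{EH}
Let $L_Z=\Delta+2\Rm$ on $(Z,e_\zeta)$. The tensor $o$ is trace free and divergence free, and
\[
L_Zo=0,\qquad |o|=\frac{2\zeta^2}{|\xi|^4+\zeta^2},\qquad\int_Z|o|^2=\pi^2\zeta^2 .
\]
Moreover $-L_Z\ge0$ on compactly supported tensors. If $L_Zk=0$, $k=O(|\xi|^{-7/4})$, and $k$ is invariant under $\mathrm{diag}(1,i)\in U(2)$, then $k\in\R o$.
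\end{lm}
\begin{proof}
For the properties of $o$ see \cite[Section 2]{BK17}. On the trace, $L_Z$ acts as $\Delta$. On $S^2_0=\Lambda^+\otimes\Lambda^-$, $-L_Z$ acts as the Hodge Laplacian on three anti-self-dual forms. This gives $-L_Z\ge0$.

The given $k$ is trace free by the maximum principle, and its three forms are closed by integration by parts. The only term slower than $|\xi|^{-4}$ in the expansion of a decaying even harmonic form is $|\xi|^{-2}$ times a constant form, which is not closed unless it vanishes. Hence $k\in L^2$. By \cite[Proposition 1.1]{B13}, the $L^2$ kernel is $\Lambda^+\otimes\Omega$, where $\Lambda^+$ stands for the parallel forms and $\Omega$ is the $L^2$ harmonic form. The map $\mathrm{diag}(1,i)$ fixes $\Omega$ and the K\"ahler form, and rotates the other two parallel forms.
\end{proof}

\subsection{The cigar orbifold}
Let $Y=\R^2\times(\R/4\pi\Z)^3$, with polar coordinates $(s,\theta)$ on $\R^2$, and
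\[
g_0=ds^2+b(s)^2d\theta^2+dz_1^2+dz_2^2+dz_3^2,\quad b=2\tanh\tfrac s2,\quad F_0=2\log\cosh\tfrac s2 .
\]
This is a steady soliton with $X_0=\nabla F_0$. Its scalar curvature $\scal_0=\cosh^{-2}\frac s2$ satisfies
\begin{equation}\label{cigar}
\Delta_{X_0}\scal_0+\scal_0^2=0,\qquad 2|{\Rm(h)}|\le\scal_0|h| .
\end{equation}

The construction depends on a small number $\e_0>0$. We fix
\[
\delta=\e_0^{1/10},\qquad S=\delta^{-1},\qquad\alpha=\tfrac1{16}.
\]
We modify $b$ and $F_0'$ on $[S-2,S-1]$, by $O(e^{-S})$ in each $C^k$, and set $b=2$, $F_0'=1$ for $s\ge S-1$. We keep the notation $g_0,F_0,X_0$, and write $L_0$ for the corresponding operator. Then $E(g_0,X_0)$ is $O(e^{-S})$ and is supported in $\{S-2\le s\le S-1\}$. With $z_0=2\theta$, the region $\{s\ge S-1\}$ is a flat cylinder over $T^4=(\R/4\pi\Z)^4$.

The involution $\iota(s,\theta,z)=(s,-\theta,-z)$ fixes the eight lines $\{\theta\in\pi\Z\}\times\{z\}$, $z\in2\pi\Z^3$. Let $\Gamma$ be generated by $\iota$, the translations by $2\pi\Z^3$, the rotation $(z_2,z_3)\mapsto(-z_3,z_2)$, and the reflection $\theta\mapsto\pi-\theta$. \textit{All tensors below are $\Gamma$-invariant}, so it suffices to consider one line.

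On a tube $\{|\xi|<4\rho_0\}$ around the line $z=0$, with $\rho_0$ small and fixed, use Fermi coordinates $(x,\xi)$. Here $x\in\R$ is arclength, $\xi_0$ is the signed distance from the axis in the cigar, and $\xi_j=z_j$ for $j\ge1$. Then $g_0=N^2dx^2+e_0$, where $N$ and $F_0$ depend only on $(x,\xi_0)$ and are even in $\xi_0$. We put $\varphi(x)=\partial_xF_0(x,0)$. The involution is $\xi\mapsto-\xi$, and the reflection is $x\mapsto-x$. Note that $\xi_0=z_0$ for $x\ge S-1$, whereas $\xi_0=2\pi-z_0$ for $x\le1-S$. This is the reversal of orientation mentioned in the introduction.

Let $\M=\M^5$ be obtained from $Y/\iota$ by replacing $\R^4/\pm1$ with $Z$ in each tube. The group $\Gamma$ acts on $\M$. For $s\ge S-1$ the slices of $\M$ are copies of a resolution $\Sigma$ of $T^4/\pm1$.

Let $\Pi$ denote averaging of tensors on $Y$ over $S^1\times T^3$. It commutes with $L_0$. A tensor that is invariant under both this torus and $\Gamma$ will be called \textit{radial}. It has the form
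\[
v=v_s\,ds^2+v_0\,b^2d\theta^2+\textstyle\sum_{j=1}^3v_j\,dz_j^2,\qquad v_2=v_3,
\]
with coefficients depending on $s$. Primes denote derivatives of the coefficients.

\section{The approximate solitons}\label{s3}
Until Section \ref{s6}, constants in $\ls$, $\asymp$ and $O(\cdot)$ are independent of $\e_0$, which is always assumed sufficiently small.

Fix a smooth $\psi_0:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Given a scale $\e$, define on the tubes
\[
\chi=\psi_0(|\xi|/\rho_0),\qquad\eta=1-\psi_0(|\xi|/\e),\qquad\rho=(|\xi|^4+\e^4)^{1/4}.
\]
Off the tubes put $\chi=0$ and $\eta=1$, and extend $\rho$ to a smooth function comparable to $1$. Given $\zeta\asymp\e^2$, define
\[
a(k)=\frac1{\pi^2\zeta^2}\int_Z\langle k^{\tan},\chi o\rangle_{e_\zeta}\,dV_{e_\zeta},
\]
where the integral is over one slice of one tube. Then $a(\chi o)=1+O(\e^4)$, and
\begin{equation}\label{abound}
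|k|\le(\e/\rho)^m\rho^{-j}\quad\Longrightarrow\quad|a(k)|\ls\e^{-j}\qquad(m+j>0).
\end{equation}
For $m=j=0$ one loses a factor $|\log\e|$.

\subsection{Interaction of the bubbles}
Fix a smooth even $2\pi$-periodic function $\mu$ of mean $1$ that vanishes within $4\rho_0$ of $2\pi\Z$. For small constants $p_0,\dots,p_3$ with $p_2=p_3$, the metric
\[
G_p=\textstyle\sum_{j=0}^3\big(1+\frac12p_j\mu(z_j)\big)^2dz_j^2
\]
on $T^4$ is flat, and it equals $e_0$ near the sixteen fixed points.

Let $\mathcal G^+$ (resp.\ $\mathcal G^-$) be the function of mean zero with poles $|\xi|^{-2}$ at the eight fixed points with $z_0=0$ (resp.\ $z_0=2\pi$), and with constant $G_p$-Laplacian elsewhere. Let $D^+$ be the operator $D$ in the orthonormal frame of $G_p$ along the coordinate axes, and let $D^-$ be its mirror image under the reflection of $z_0$. Then
\[
B_p=-\tfrac18(D^+\mathcal G^++D^-\mathcal G^-)-\chi H
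\]
is smooth on $T^4$ and depends smoothly on $p$.

\begin{lm}\label{interaction}
The metric $\gamma=G_p+\chi(e_\zeta-e_0)+\zeta^2\eta B_p$ on $\Sigma$ satisfies
\[
\Ric(\gamma)=O(\e^8\rho^{-6}),\quad a(-2\Ric(\gamma))=c(p)\zeta^2+O(\e^6),\quad\int_\Sigma\scal_\gamma=O(\e^8).
\]
Here $c(p)$ is smooth in $p$, and
\begin{equation}\label{cpos}
c:=c(0)=\frac1{16\pi}\sum_{k\in\Z^3\setminus0}\frac{(k_2^2+k_3^2)^2}{|k|\sinh(2\pi|k|)}>0 .
\end{equation}
The estimates persist under $\rho\nabla$, $\zeta\partial_\zeta$, $\e\partial_\e$ and $\partial_p$.
\end{lm}
\begin{proof}
If $\Delta\psi$ is constant, then $D^\pm\psi$ is harmonic and divergence free, and has constant trace. It therefore solves the linearized Ricci flat equation. Hence $\Ric(\gamma)=O(\e^8)$ outside the balls $\{|\xi|\le\rho_0\}$.

In such a ball, with $z_0=0$ at the center, $\gamma=e_\zeta+k$ with $k=\zeta^2\eta B_p$ and
\[
B_p=-\tfrac18\big(D^+(\mathcal G^+-|\xi|^{-2})+D^-\mathcal G^-\big).
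\]
Comparing $e_\zeta$ with $e_0$ gives $L_Zk=O(\e^8\rho^{-6})$ and $w_k:=\dv k-\frac12\nabla\tr k=O(\e^8\rho^{-5})$. Also
\[
-2\Ric(\gamma)=L_Zk-\mathcal L_{w_k}e_\zeta+O(\e^8+\e^{12}\rho^{-6}).
\]
This proves the first estimate.

For the third estimate, the linearized scalar curvature in the ball is $\dv(\dv k-d\tr k)$. Its boundary term is $O(\e^8)$, because $\dv B_p=d\tr B_p=0$ for $e_0$. The quadratic terms integrate to $O(\e^8)$.

For the second estimate, integrate by parts using $L_Zo=0$ and $\dv o=0$:
\[
\pi^2\zeta^2a(-2\Ric\gamma)=2\zeta^4\int_{\{|\xi|=\rho_0\}/\pm1}\big(\langle\partial_\nu B_p,H\rangle-\langle B_p,\partial_\nu H\rangle\big)+O(\e^{10}).
\]
On $\R^4$, $\Delta H$ is $\frac{\pi^2}2D$ applied to the Dirac mass. So the integral equals $-\frac{\pi^2}4(D^*B_p)(0)$, where $D^*$ is the formal adjoint of $D=D^+$. With $\Delta'=\partial_2^2+\partial_3^2$, the symbols give
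\[
D^*D^+=2\Delta^2,\qquad D^*D^-=\Delta^2+(\Delta-2\Delta')^2 .
\]
Thus $c(p)=\frac14(\Delta')^2\mathcal G^-(0)$. Let $p=0$. For $k\ne0$, the coefficient $g_k(z_0)$ of $e^{i(k_1z_1+k_2z_2+k_3z_3)}$ in $\mathcal G^-$ is $4\pi$-periodic, and $-g_k''+|k|^2g_k$ is $(2\pi)^{-1}$ times the Dirac mass at $2\pi$. Hence $g_k(0)=(4\pi|k|\sinh2\pi|k|)^{-1}$, which gives \eqref{cpos}. The same computations apply to derivatives.
\end{proof}

\subsection{Weights and parameters}
Let $\langle t\rangle\ge0$ be smooth and even, and equal to $|t|$ for $|t|\ge1$. Define
\begin{gather*}
\e(t)=(\e_0^{-4}+2c\langle t\rangle)^{-1/4},\\
\sigma=\e_0^2e^{-\delta|t|}+\e^4,\qquad\tau=\e_0e^{-\delta|t|}+\e^4,\qquad w=\sigma\e^{7/4}.
\end{gather*}
These functions are evaluated at $x$ on the tubes and at $s$ elsewhere. From now on $\eta$ and $\rho$ are defined using this $\e$. Since $e^{-\delta|t|}\ls(\e/\e_0)^3$,
\begin{equation}\label{weights}
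\sigma\le\tau\ls\e,\quad\e^2\tau\ls\sigma\ls\e^2,\quad\sigma^2\ls\e^3\tau,\quad\int_0^\infty w\ls\e_0^{7/4}.
\end{equation}
For $|t|\le S+1$ we have $\sigma\asymp\e_0^2$ and $\tau\asymp\e_0$.

For a tensor $k$ on $\M$, let $|k|_j(q)$ be its scale-invariant $C^{j,\alpha}$ norm on a ball around $q$ whose radius is a small fixed multiple of $\rho(q)$. For functions of one variable and for radial tensors, $|\cdot|_j$ is the $C^{j,\alpha}$ norm at unit scale. In this section and the next two, $k=O(\omega)$ means $|k|_0\ls\omega$.

Let $\mathcal C$ be the convex set of pairs $(u,v)$, where $u(x)$ is an even function and $v$ is a radial tensor, such that
\begin{gather*}
|u|\le\delta,\qquad|u'|_1\le\delta\tau,\\
\|v\|_{C^\alpha(\{s\le2\})}\le\delta w(0),\qquad|v'|_1\le\delta w\ \text{ on }[1,\infty).
\end{gather*}
Given $(u,v)\in\mathcal C$, put $\chi_S=1-\psi_0(s-S+1)$ and
\[
\zeta=\e^2e^u,\qquad\ell=\log\zeta,\qquad p=\chi_Sv,\qquad N_p=1+\tfrac12p_s .
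\]
Since $\delta S=1$, we have
\begin{equation}\label{param}
|\ell'|_1\ls\tau,\qquad|p'|_1+|v-p|_0\ls w,\qquad|p|\ls\e_0^{7/4}.
\end{equation}

We now define $(\hat g,\hat X)$ on $\M$. On the tubes, for $|x|\le S$, set
\begin{gather*}
\hat g=\hat N^2dx^2+e_0+\chi(e_{\zeta(x)}-e_0),\qquad\hat X=\nabla\hat F,\\
\hat N=1+\eta(N-1),\qquad\hat F=F_0(x,0)+\eta\big(F_0-F_0(x,0)\big).
\end{gather*}
On the rest of $\{s\le S\}$ set $(\hat g,\hat X)=(g_0,X_0)$. For $s\ge S-1$ set
\begin{gather*}
\hat g=N_p^2ds^2+\gamma_s,\qquad\gamma_s=G_p+\chi(e_\zeta-e_0)+\chi_S\zeta^2\eta B_p,\\
\hat X=\Big(1+\tfrac12\big(p_s'-\textstyle\sum_jp_j'\big)\Big)\partial_s .
\end{gather*}
The definitions agree on the overlap. We have $\hat g\in C^{2,\alpha}$ and $\hat X\in C^{1,\alpha}$, and $\hat X^\flat$ is closed. The metrics $\hat g$ are uniformly equivalent in $|\cdot|_2$, and all norms are computed with the one for $u=v=0$. Write $\hat E$ and $\hat L$ for the associated tensor and operator. Now $a(k)$ is an even function of $x$.

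For a positive function $\vartheta$ on $[0,\infty)$ with $|\vartheta'|\le\delta\vartheta$, such as $\vartheta=\sigma$, define
\[
\|h\|_\vartheta=\sup_\M\frac{|h|_2}{\vartheta(\e/\rho)^{7/4}},\qquad\|k\|'_\vartheta=\sup_\M\frac{\rho^2|k|_0}{\vartheta(\e/\rho)^{7/4}} .
\]

\subsection{The error}
\begin{prop}\label{error}
For $(u,v)\in\mathcal C$ the following hold.
\begin{enumerate}
\item $\hat E=E_0+O(\sigma\e^2\rho^{-4}+\e_0w)$, where $E_0=O(w)$ and $\Pi E_0=L_0p$. In particular $\|\hat E\|'_\sigma\ls1$.
\item $a(\hat E)=\ell''+\varphi\ell'+c\zeta^2+O(\e_0\tau)$.
\item If $\|h\|_\sigma\ls1$, then
\[
a(\hat Lh+Q(h))=N_p^{-2}a(h)''+\varphi\,a(h)'+O(\e^{1/2}\tau).
\]
\end{enumerate}
\end{prop}
\begin{proof}
\textit{The region $s\le S$.} Here $E_0=0$, and off the tubes $\hat E=O(e^{-S})$. On a tube we use \eqref{block}. The slice metric $\gamma$ is Ricci flat where $\chi=1$, and has Ricci curvature $O(\e^4)$ elsewhere. The functions $\hat N-1$ and $\hat F-F_0(x,0)$ are $O(\rho^2)$, with scale-invariant derivative bounds. Also $K=\ell'\chi o/2\hat N$, with $o$ trace free and divergence free. Hence $\hat E=O(1)$ for $\rho\ls\e$.

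Where $\eta=1$, subtract the same formulas for $(g_0,F_0)$. Since $\gamma-e_0=O((\e/\rho)^4)$, we obtain $\hat E=O((\e/\rho)^4)$ on the whole tube. This proves (1).

The tangential part is
\begin{align*}
\hat E^{\tan}={}&-2\Ric(\gamma)+2\big(\hat N^{-1}\Hess_\gamma\hat N+\Hess_\gamma\hat F\big)\\
&+2\hat N^{-1}\partial_xK+2\nu(\hat F)K+K*K .
\end{align*}
The soliton equation on $Y$ gives $\partial_{\xi_0}^2(N+F_0)=O(e^{-S})$ at $\xi=0$. So the quadratic terms of $\hat N$ and $\hat F$ cancel, and the bracket is $O(\rho^2)$. The bracket is $O(e^{-S})$ if $\gamma$ and $\eta$ are replaced by $e_0$ and $1$, so it is in fact $O(\rho^2(\e/\rho)^4)$. Therefore
\[
\hat E^{\tan}=(\ell''+\varphi\ell')\chi o+O(\e^4\rho^{-2}).
\]
Now (2) follows from \eqref{abound}, as $\e^2\asymp\e_0\tau$ in this region.

\textit{The region $s\ge S$.} The metrics $G_p$ are flat. By \eqref{block}, the terms of $\hat E$ that are linear in $p$ and independent of $\zeta$ add up to
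\[
E_0=\Big(p_s''+p_s'+\sum_j(\mu(z_j)-1)p_j''\Big)ds^2+\sum_j(p_j''+p_j')\mu(z_j)dz_j^2 .
\]
Thus $\Pi E_0=p''+p'=L_0p$, and $E_0^{\tan}=0$ on the tubes. For $s\ge S+1$,
\[
\hat E=E_0-2\Ric(\gamma_s)+(N_p^{-2}\ell''+\ell')\chi o+O\big(\e_0w+\e\tau(\e/\rho)^3\big).
\]
Indeed, the remaining terms are of three kinds:
\begin{itemize}
\item terms nonlinear in $p$ alone, each containing $p'$ or $p''$, which are $O(\e_0w)$;
\item products of $\ell'\chi o$ with $\ell'$ or $p'$, which are $O(\tau^2(\e/\rho)^4)$;
\item terms from $s$-derivatives of $\zeta^2\eta B_p$, or from the $\gamma_s$-trace and divergence of $\chi o$, which are $O(\tau\e^4/\rho)$.
\end{itemize}
Lemma \ref{interaction} and \eqref{abound}--\eqref{param} give (1) and (2). On $S\le s\le S+1$ the cutoff $\chi_S$ adds $O(\e^4\rho^{-2})$, which is admissible as before. All terms depend smoothly on $x$ and on the $2$-jets of $\ell$ and $p$, so (2) holds in $C^\alpha$ at unit scale.

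\textit{Proof of (3).} By \eqref{abound} and \eqref{weights}, $|a(Q(h))|\ls\sigma^2\e^{-2}\ls\e\tau$. On $\operatorname{supp}\chi$, compare $\hat L$ with the operator
\[
N_p^{-2}\partial_x^2+\varphi\partial_x+L_Z
\]
acting on tangential components, where $L_Z$ is taken for $e_{\zeta(x)}$. In scale-invariant terms the coefficients differ by $O(\rho^2\mathbf 1_{\{s\le S+1\}}+\e^4+\tau\rho)$. The contribution of this difference to $a$ is at most a constant times
\[
\sigma\mathbf 1_{\{s\le S+1\}}+\sigma\e^2+\sigma\tau/\e\ls\e\tau .
\]
Next, $L_Z(\chi o)$ is $O(\e^4)$ and is supported where $\rho\asymp1$, so $|a(L_Zh^{\tan})|\ls w\ls\e\tau$. Finally, the first two $x$-derivatives of the integral kernel of $a$ are $O(\tau\rho^{-4})$. Hence
\begin{equation}\label{comm}
|a(\partial_xh)-a(h)'|\ls\sigma\tau,\qquad|a(\partial_x^2h)-a(h)''|\ls\sigma\tau/\e .
\end{equation}
These estimates hold in $C^\alpha$ at scale $\e$. Passing to unit scale costs a factor $\e^{-\alpha}$.
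\end{proof}

We record two elementary facts. First, by integration over the orbits, for any admissible weight $\vartheta$,
\begin{equation}\label{avg}
\begin{aligned}
k=O(\vartheta\e^{7/4}\rho^{-7/4})&\ \Longrightarrow\ \Pi(\eta k)=O(\vartheta\e^{7/4})\text{ on }Y,\\
k=O(w\rho^{-31/8})&\ \Longrightarrow\
\begin{cases}\Pi(\eta k)=O(w)&\text{for }s\ge\frac12,\\ |\Pi(\eta k)|\ls ws^{-7/8}&\text{for }s\le1.\end{cases}
\end{aligned}
\end{equation}
The first line uses $\frac74+\alpha<3$, and the second uses $\frac{31}8+\alpha<4$. Second, if $A(x)$ is bounded by $\vartheta$ in $C^\alpha$ at scale $\e$, then
\begin{equation}\label{mass}
\e^{-2}A\chi o=O\big(\vartheta\rho^{-2}(\e/\rho)^{15/8}\big).
\end{equation}
This applies to $A=a(h)$ when $h=O(\vartheta(\e/\rho)^{7/4})$.

\section{The linear estimate}\label{s4}
The operator $\hat L$ is almost degenerate in the directions that change the size of the bubbles or the shape of the torus. We add a mass term in each of them, and set
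\[
\mathcal Ah=\hat Lh-\eta\Pi(\eta h)-\e^{-2}a(h)\chi o .
\]
In Section \ref{s5} the parameters will be chosen so that the added terms disappear.

\begin{prop}\label{linear}
There is a constant $C$ such that, for small $\e_0$, all $(u,v)\in\mathcal C$ and all $\vartheta$ with $|\vartheta'|\le\delta\vartheta$, the operator $\mathcal A$ is an isomorphism between the spaces of $\Gamma$-invariant tensors with norms $\|\cdot\|_\vartheta$ and $\|\cdot\|'_\vartheta$, and
\[
\|h\|_\vartheta\le C\|\mathcal Ah\|'_\vartheta .
\]
\end{prop}
\begin{proof}
We use a blow-up argument of a type that is standard in gluing along submanifolds, see for instance \cite{W13}. Let $\mathcal A_\lambda=\mathcal A-\lambda\rho^{-2}$.

The weight $\vartheta(\e/\rho)^{7/4}$ is comparable to a smooth function $\omega$ with $|\Delta_{\hat X}\omega|\le C_1\rho^{-2}\omega$. For $\Lambda\ge2C_1$, exhaustion and the maximum principle give a right inverse of $\Delta_{\hat X}-\Lambda\rho^{-2}$ of norm $\ls\Lambda^{-1}$ between the weighted sup norms. The other terms of $\mathcal A$ are bounded in these norms. A Neumann series and Schauder estimates show that $\mathcal A_\Lambda$ is onto for a large fixed $\Lambda$. By the continuity method, it suffices to prove the estimate for $\mathcal A_\lambda$, uniformly in $\lambda\in[0,\Lambda]$. By Schauder estimates, \eqref{avg}, \eqref{mass} and interpolation, it suffices to bound the weighted sup norm of $h$.

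Suppose this fails. Then there are $\e_0\to0$, $\lambda_i\to\lambda$, and tensors $h_i$ of weighted sup norm $1$ with $\|\mathcal A_{\lambda_i}h_i\|'_{\vartheta_i}\to0$. Choose $q_i$ where the weighted size of $h_i$ is at least $\frac12$, and divide $h_i$ by the weight at $q_i$. Since $\delta\to0$, the functions $\vartheta_i$ and $\e$ are asymptotically constant at bounded distance from $q_i$, and $u,p\to0$. After passing to a subsequence, and rescaling by $\rho(q_i)^{-2}$ if $\rho(q_i)\to0$, we obtain a nonzero limit $h$ in one of three cases.

\textit{Case 1: $\rho(q_i)\ls\e(q_i)$.} Normalizing the scale, the limit lives on $\R\times(Z,e_1)$ and satisfies
\[
(\partial_x^2+L_Z-\lambda\rho^{-2})h=A(x)o,\qquad A=\pi^{-2}\int_Z\langle h,o\rangle,\qquad|h|\ls\rho^{-7/4}.
\]
Here $L_Z$ acts as the rough Laplacian on the components containing $dx$. Let $\psi=\psi_0(|x|/T)\psi_0(\rho/T)$. Testing with $\psi^2h$ and using $-L_Z\ge0$ gives
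\begin{align*}
&\int\big(|\partial_x(\psi h)|^2+\lambda\rho^{-2}|\psi h|^2\big)+\pi^2\int\psi_0(|x|/T)^2A^2\,dx\\
&\qquad\le\int|\nabla\psi|^2|h|^2+CT^{-3/4}\le CT^{-1/2}.
\end{align*}
Hence $\partial_xh=0$, $\lambda h=0$ and $A=0$. The components containing $dx$ are harmonic and decay, so they vanish. By Lemma \ref{EH} the tangential part is a multiple of $o$, and it vanishes because $A=0$.

\textit{Case 2: $\rho(q_i)\to0$ and $\rho(q_i)/\e(q_i)\to\infty$.} The nonlocal terms disappear by \eqref{avg} and \eqref{mass}. The limit lifts to $\R\times(\R^4\setminus0)$, where $|h|$ is subharmonic and $|h|\ls|\xi|^{-7/4}$. Since $\frac74<2$, $|h|$ is subharmonic across $\xi=0$. The mean value inequality on large balls gives $h=0$.

\textit{Case 3: $\rho(q_i)$ is bounded below.} The limit lives on the unmodified soliton $Y$, or on $\R\times T^4$ with $X_0=\partial_s$, away from the lines. It satisfies
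\[
(L_0-\lambda\rho^{-2}-\Pi)h=0,\qquad|h|\ls\rho^{-7/4}.
\]
As in Case 2, the inequality $\Delta_{X_0}|h|\ge-|h|-C$ extends across the lines. So $h$ is bounded, and we may integrate by parts as if the lines were absent.

On $T^4$ we have $-\Delta+\Pi\ge2c_1$ for some $c_1>0$. Hence the $L^2$ norm $y(s)$ of $h$ on the slices is bounded and satisfies weakly
\[
y''+(1+O(e^{-s}))y'\ge c_1y
\]
for large $s$. On the cylinder this holds for all $s$, without the error term, and forces $y=0$. On $Y$ it gives $y\ls e^{-s}$, so we may test the equation with $he^{F_0}$. By \eqref{cigar},
\[
0\ge\int\big(|\nabla h|^2-\scal_0|h|^2+|\Pi h|^2\big)e^{F_0}=\int\big(\scal_0^2|\nabla(h/\scal_0)|^2+|\Pi h|^2\big)e^{F_0}.
\]
Thus $h/\scal_0$ is parallel, hence invariant under $S^1\times T^3$. So $h=\Pi h=0$.

Each case contradicts $h\ne0$.
\end{proof}

\section{Main Theorem - existence}\label{s5}
The parameters will be determined by the following equations.

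\begin{lm}\label{ode}
\begin{enumerate}
\item If $k$ is even and $|k|_0\le\tau$, then the solution of
\[
u''+\varphi u'+2c\e^4u=k,\qquad u(0)=u'(0)=0,
\]
is even and satisfies $|u|\ls1$ and $|u'|_1\ls\tau$.
\item Let $k$ be radial, with $|k|_0\le w$ for $s\ge\frac12$ and $|k|\le ws^{-7/8}$ for $s\le1$. Then there is a unique radial $v\in W^{2,2}_{\rm loc}$ with $L_0v=k$ and $v=0$ on $\{s=1\}$. It satisfies $\|v\|_{C^\alpha(\{s\le2\})}\ls w(0)$, and $|v'|_1\ls w$ on $[1,\infty)$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) Let $\kappa=2c\e^4$ and $y=u'+\kappa u$. For $x\ge0$,
\[
y'+(\varphi-\kappa)y=k+\big((\varphi-1)\kappa+\kappa'-\kappa^2\big)u .
\]
The last coefficient is $O(\e_0^3\tau)$, and $\varphi-\kappa\ge\frac12$ for $x\ge2$. With $U=\sup_{[0,T]}|u|$, it follows that $|y|\ls(1+\e_0^3U)\tau$ on $[0,T]$. Hence
\[
|u(x)|\le\int_0^xe^{-\int_t^x\kappa}|y(t)|\,dt\ls(1+\e_0^3U)(\e_0/\delta+1).
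\]
So $U\ls1$, and the other bounds follow from the equation.

(2) By \eqref{cigar} and $\scal_0>0$, the Dirichlet problem on $\{s\le1\}$ is uniquely solvable. Since $s^{-7/8}$ is square integrable on the disc, the solution is bounded in $W^{2,2}\subset C^\alpha$ of the disc. For $s\ge1$ we continue it as a solution of the system
\[
v''+v'=k+O(e^{-s})v+O(e^{-s})v'.
\]
As $|w'|\ls\delta w$, Gr\"onwall's inequality gives the stated bounds.
\end{proof}

\begin{prop}\label{exist}
For small $\e_0$ there are $(u,v)\in\mathcal C$ and $h$ with $\|h\|_\sigma\ls1$ and $a(h)=0$, such that $g=\hat g+h$ and $X=\hat X+W(h)$ satisfy $E(g,X)=0$.
\end{prop}
\begin{proof}
Fix $(u,v)\in\mathcal C$, and write $V=\Pi(\eta h)+p-v$. We first solve
\begin{equation}\label{modified}
E(\hat g+h,\hat X+W(h))=\eta V+\e^{-2}a(h)\chi o .
\end{equation}
By \eqref{deturck}, this is
\[
\mathcal Ah=-\hat E+\eta(p-v)-Q(h).
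\]
The first two terms on the right have $\|\cdot\|'_\sigma\ls1$. Since $\sigma+\rho^2|\hat E|_0\ls\e_0^2$, the map $Q$ has Lipschitz constant $O(\e_0^2)$ on any fixed ball. By Proposition \ref{linear}, \eqref{modified} has a unique solution $h$ in a ball $\|h\|_\sigma\le C_2$, with $C_2$ independent of $\e_0$, $u$ and $v$. Note that $V=O(w)$.

\textit{The equation for $u$.} From the definition of $\e$ and $|u|\le\delta$,
\[
\ell''+\varphi\ell'+c\zeta^2=u''+\varphi u'+2c\e^4u+O(\delta^2\tau).
\]
Also $a(\eta V)=O(w|\log\e|)=O(\e\tau)$. Apply $a$ to \eqref{modified} and use Proposition \ref{error}. With $A=a(h)$, we get
\begin{equation}\label{eqA}
N_p^{-2}A''+\varphi A'-a(\chi o)\e^{-2}A=k_1-(u''+\varphi u'+2c\e^4u),
\end{equation}
where $k_1=O(\delta^2\tau)$.

\textit{The equation for $v$.} Let $m=\Pi(\eta^2)\ge\frac12$, and put
\begin{equation}\label{eqV}
k_2=L_0(\Pi(\eta h)+p)-mV .
\end{equation}
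Multiply \eqref{modified} by $\eta$ and average. Since $\Pi E_0=L_0p$,
\[
k_2=\Pi\Big[\big(L_0(\eta h)-\eta\hat Lh\big)+(E_0-\eta\hat E)-\eta Q(h)+\eta\e^{-2}A\chi o\Big].
\]
On $\operatorname{supp}\eta$, the coefficients of $\hat L$ and $L_0$ differ by $O((\e/\rho)^4+\e_0)$ in scale-invariant terms. The function $1-\eta$ is supported where $\rho\ls\e$. By Proposition \ref{error}(1) and \eqref{mass}, each of the four terms is therefore
\[
O\big(w\rho^{-15/4}((\e/\rho)^{1/8}+\e_0)\big)=O(\e_0^{1/8}w\rho^{-31/8}).
\]
The averaging estimate \eqref{avg} shows that $\e_0^{-1/8}k_2$ satisfies the hypothesis of Lemma \ref{ode}(2), up to a constant factor.

\textit{The fixed point.} Let $u^+$ and $v^+$ be the solutions in Lemma \ref{ode} with right sides $k_1$ and $k_2$. Since $\delta^2\ll\delta$ and $\e_0^{1/8}\ll\delta$, we have $(u^+,v^+)\in\mathcal C$.

Give $\mathcal C$ the topology of $C^2_{\rm loc}(\R)$ for $u$, and of $C^0(\{s\le2\})\cap C^2_{\rm loc}([1,\infty))$ for $v$. Then $\mathcal C$ is compact. If $(u_i,v_i)\to(u,v)$, every subsequential $C^2_{\rm loc}$ limit of the $h_i$ solves \eqref{modified} in the same ball, so it equals $h$. Thus $k_1$ and $k_2$ converge locally uniformly, and $(u,v)\mapsto(u^+,v^+)$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point.

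At the fixed point the right side of \eqref{eqA} vanishes. As $A$ is bounded, the maximum principle gives $A=0$. Also $L_0v=k_2$, so \eqref{eqV} reads $(L_0-m)V=0$. Hence
\[
\big(\Delta_{X_0}+\scal_0-m+O(e^{-S})\big)|V|\ge0 .
\]
By \eqref{cigar}, the operator on the left maps $\scal_0+\frac14$ to a function at most $-\frac1{10}$. As $V$ is bounded, the maximum principle gives $V=0$. So the right side of \eqref{modified} vanishes.
\end{proof}

The metric $g$ is complete and $C^{2,\alpha}$. In harmonic coordinates, the equations $E(g,X)=0$ and $\Delta X+\Ric(X)=0$ form an elliptic system, so $g$ and $X$ are smooth in the harmonic atlas \cite{DK81}. That atlas is $C^{3,\alpha}$-compatible with the original one.

\begin{prop}\label{gradient}
There is a smooth function $F$ with $X=\nabla F$.
\end{prop}
\begin{proof}
Choose $F_1\in C^{2,\alpha}(\M)$ equal to $\int_0^sN_p^2$ for large $s$. Since $p'$ is integrable and $|h|+|\nabla h|\to0$, the field $U_0=X-\nabla F_1$ tends to $0$ at infinity, while $\Delta_XF_1$ and $|\nabla F_1|^2$ tend to the same positive limit. In particular $\Delta_Xe^{-F_1/2}<0$ outside a compact set.

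Let $\mathcal VU=\Delta U+[X,U]+\Ric(U)$. The soliton equation gives
\[
\mathcal VX=0,\qquad\mathcal V\nabla\psi=\nabla\Delta_X\psi,\qquad\langle\mathcal VU,U\rangle=\langle\Delta_XU,U\rangle .
\]
For $\lambda>0$, solve $(\Delta_X-\lambda)F_\lambda=-\lambda F_1$ with $F_\lambda-F_1$ bounded. Then $U_\lambda=X-\nabla F_\lambda$ satisfies $(\mathcal V-\lambda)U_\lambda=-\lambda U_0$, and so
\[
(\Delta_X-\lambda)|U_\lambda|\ge-\lambda|U_0| .
\]
By Schauder estimates at scale $\rho$, $U_\lambda$ grows at most polynomially. For small $\beta>0$, $e^{\beta F_1}$ is a supersolution of $\Delta_X-\lambda$. The maximum principle therefore gives $|U_\lambda|\le\sup|U_0|$ and then, for large $t$,
\[
|U_\lambda|\le\sup_{\{F_1\ge t\}}|U_0|+e^{(t-F_1)/2}\sup_\M|U_0|\qquad\text{on }\{F_1\ge t\}.
\]
Along a sequence $\lambda\to0$, $U_\lambda$ converges locally to a field $U$ with $\mathcal VU=0$ and $U\to0$ at infinity. Since $\Delta_X|U|\ge0$, we have $U=0$. Thus $X$ is a locally uniform limit of gradients, hence a gradient.
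\end{proof}

\section{Main Theorem - curvature estimates}\label{s6}
We now fix a small $\e_0$ and the soliton $(\M^5,g,-F)$ constructed above. Constants may depend on $\e_0$, and estimates are for large $s$. Then
\[
\sigma\asymp\tau\asymp\e^4\asymp s^{-1},\qquad w\asymp\e^{23/4},\qquad|h|_2+\rho|W(h)|_1\ls w\rho^{-7/4}.
\]
The slices $\Sigma_s$ have bounded diameter and volume comparable to $1$, and $\nabla F=\partial_s+o(1)$. Hence $F\asymp r\asymp s$.

\begin{prop}\label{ricci}
We have $|{\Ric}|\ls\e^4(\e/\rho)^{7/4}$. Moreover,
\[
\max_{\Sigma_s}|{\Ric}|\asymp s^{-1},\qquad\int_{\Sigma_s}|{\Ric}|^2\gtrsim s^{-3}.
\]
\end{prop}
\begin{proof}
Write $T=\Ric(g)$ and $W=W(h)$. The soliton equation gives
\begin{equation}\label{split}
2T=\mathcal L_{\hat X}\hat g+\mathcal L_{\hat X}h+\mathcal L_Wg ,
\end{equation}
so $|T|_0\ls w\rho^{-15/4}$. By \eqref{avg}, $|\Pi(\eta T)|_0\ls w$. By Schauder estimates for the equation $L_gT=0$ of Lemma \ref{identities}, $\|T\|_{\e^2}<\infty$.

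We next compute $a(T)$ from \eqref{split}. The first term contributes $\ell'+O(\e^5)$. The tangential part of the second is a bounded multiple of $\partial_sh^{\tan}$. Since $a(h)=0$, it contributes $O(\e^8)$ by \eqref{comm}. The tangential part of the third is
\[
\mathcal L_{W^{\tan}}e_\zeta+O(\e^4w\rho^{-15/4}).
\]
The error contributes $O(\e^6)$ by \eqref{abound}. As $\dv o=0$, integration by parts moves the derivative in $\mathcal L_{W^{\tan}}e_\zeta$ onto $\chi$, and this term contributes $O(w)$. Therefore, in $C^\alpha$ at scale $\e$,
\begin{equation}\label{aT}
2a(T)=\ell'+O(\e^5)=-c\e^4+u'+O(\e^5).
\end{equation}
Since $|u'|\le2\delta\e^4$ for large $s$, and $\delta\ll c$, we get $|a(T)|\asymp\e^4$.

Now apply Proposition \ref{linear} with $\vartheta=\e^4+\lambda\e^2$ and $\lambda>0$, for which $\|T\|_\vartheta<\infty$. We have
\[
\mathcal AT=(\hat L-L_g)T-\eta\Pi(\eta T)-\e^{-2}a(T)\chi o .
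\]
The norm of $\hat L-L_g$ is at most $\e_0^2$ times a constant independent of $\e_0$ and $\vartheta$, so the first term can be absorbed. By \eqref{mass} and \eqref{aT}, the other two terms are bounded in $\|\cdot\|'_{\e^4}$. So $\|T\|_\vartheta$ is bounded independently of $\lambda$. Letting $\lambda\to0$ proves the first assertion.

By the Cauchy--Schwarz inequality, $\int_{\Sigma_s}|T|^2\gtrsim\zeta^2a(T)^2\asymp\e^{12}$. Finally, for $\Lambda\ge2$,
\[
|a(T)|\le C(\log\Lambda)\max_{\Sigma_s}|T|+C\Lambda^{-7/4}\e^4,
\]
as one sees by splitting the integral at $\rho=\Lambda\e$. A large fixed $\Lambda$ gives $\max_{\Sigma_s}|T|\gtrsim\e^4$.
\end{proof}

\begin{prop}\label{scalar}
We have $\scal\asymp s^{-2}$.
\end{prop}
\begin{proof}
Since $\scal\to0$ and $\Delta_X\scal=-2|{\Ric}|^2\not\equiv0$, we have $\scal>0$. As $\Ric$ and $\nabla F$ are bounded, the Harnack and weak Harnack inequalities for $\Delta_X$ hold with uniform constants on balls of bounded radius \cite{SC92}.

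\textit{Upper bound.} Let $\nu$ and $K$ be the unit normal and the second fundamental form of $\Sigma_s$ for $g$. Then $|K|+\big|\nu-X/|X|\big|\ls w\rho^{-11/4}$. The Gauss equation, Lemma \ref{identities} and Proposition \ref{ricci} give
\begin{align*}
\scal&=\scal_{\Sigma_s}+2\Ric(\nu,\nu)+|K|^2-(\tr K)^2\\
&\le\scal_{\Sigma_s}+C|\nabla\scal|+Cw^2\rho^{-11/2}.
\end{align*}
The last term has integral $O(\e^{10})$. The total scalar curvatures of $\gamma_s+h^{\tan}$ and $\gamma_s$ differ by at most
\[
C\int_\Sigma\big(|{\Ric}(\gamma_s)||h|+w^2\rho^{-11/2}\big)\ls\e^{10}.
\]
By Lemma \ref{interaction} we conclude that
\begin{equation}\label{gauss}
\int_{\Sigma_s}\scal\le C\int_{\Sigma_s}|\nabla\scal|+Cs^{-2}.
\end{equation}

Suppose that $s^2\scal$ is unbounded. Maximizing $\scal/((1+r)^{-2}+\lambda)$ and letting $\lambda\to0$, we find $q_i\to\infty$ such that $s(q_i)^2\scal(q_i)\to\infty$, and $\scal\le(1+o(1))\scal(q_i)$ on every ball of fixed radius around $q_i$. On these balls $\Delta_X\scal=O(s^{-2})=o(\scal(q_i))$. The Harnack inequality, applied to $1+o(1)-\scal/\scal(q_i)$, shows that $\scal/\scal(q_i)\to1$ uniformly on such balls. The Caccioppoli inequality then gives $\nabla\scal/\scal(q_i)\to0$ in $L^2$. Integrating \eqref{gauss} over a unit interval yields $\scal(q_i)\ls s(q_i)^{-2}$, a contradiction.

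\textit{Lower bound.} For large $t$ let $I(t)=\int_{\{F=t\}}\scal|\nabla F|$. The level sets have bounded area, because $\int_{\{F=t\}}|\nabla F|=\int_{\{F\le t\}}\scal$ is bounded. In particular $I(t)\to0$. We have
\[
\dv(\scal\nabla F)=\langle\nabla\scal,\nabla F\rangle+\scal^2,\qquad\dv(e^F\nabla\scal)=-2e^F|{\Ric}|^2 .
\]
It follows that
\[
I'(t)=-2\int_{\{F\le t\}}|{\Ric}|^2e^{F-t}+\int_{\{F=t\}}\frac{\scal^2}{|\nabla F|}.
\]
For a fixed $C$, the set $\{t-C\le F\le t\}$ contains all slices $\Sigma_s$ with $s$ in some unit interval. By Proposition \ref{ricci} and the upper bound, $I'(t)\le-C^{-1}t^{-3}+Ct^{-4}$. So $I(t)\gtrsim t^{-2}$, and $\int_{\{t\le F\le t+1\}}\scal\gtrsim t^{-2}$ by the coarea formula. This region has bounded diameter, so the weak Harnack inequality gives the pointwise bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=5$ and $f=-F$. The bounds \eqref{m1} were observed at the start of this section. Proposition \ref{scalar} gives \eqref{m2}, and Proposition \ref{ricci} gives the first part of \eqref{m3}.

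We have $|{\Rm}(g)|\ls\e^4\rho^{-6}+1$. In the region $\rho\le2\e$, the metric $\zeta^{-1}g$ converges in $C^2$ to the corresponding part of $\R\times(Z,e_1)$, which is not flat. Hence
\[
\max_{\Sigma_s}|{\Rm}|\asymp\e^{-2}\asymp s^{1/2},
\]
which is the second part of \eqref{m3}. For $n>5$, take the product with a flat torus $T^{n-5}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $n\le3$, $|{\Rm}|\le C|{\Ric}|$. For $n=4$ we have $\scal\to0$, so $|{\Rm}|\le C\scal$ by \cite{C19}. For $n\ge5$, Theorem \ref{main} gives a counterexample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
As $s\to\infty$, $p(s)$ converges to some $p_\infty$, while $\zeta$ and $h$ tend to $0$. So $g$ converges to the flat metric $N_{p_\infty}^2ds^2+G_{p_\infty}$ away from the singular lines. The parts of the slices with $|\xi|\le\lambda$ have diameter $O(\lambda+\e)$. This gives the Gromov--Hausdorff limit. Based at points of the exceptional spheres, $\zeta^{-1}g$ converges in $C^2_{\rm loc}$ to $\R\times(Z,e_1)$. Finally, $\scal$ is integrable by \eqref{m1} and \eqref{m2}.
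\end{proof}

\end{document}
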